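\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\tw}{\operatorname{tw}}
\newcommand{\pw}{\operatorname{pw}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\dft}{\operatorname{def}}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathsf T}
\newcommand{\bb}{\mathbf b}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}

\title{Polylogarithmic Inapproximability of Treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

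\begin{document}
\maketitle

\begin{abstract}
The treewidth of an $n$-vertex graph can be approximated within $O(\sqrt{\log n})$ in polynomial time, and it was recently shown that no constant ratio is achievable unless $\mathrm P=\mathrm{NP}$. This leaves open whether a slowly growing ratio, such as $\log\log n$, is possible.

We show that it is not, unless NP has quasi-polynomial-time algorithms. Under that assumption, there is a constant $c>0$ such that \textsc{Treewidth} cannot be approximated within $(\log n)^c$. The best polynomial-time ratio is therefore $(\log n)^{\Theta(1)}$. The same lower bound holds for \textsc{Pathwidth} and \textsc{Treedepth}. The proof is a deterministic and self-contained reduction from \textsc{3-Coloring}.
\end{abstract}

\section{Introduction}\label{sec:intro}

Many hard graph problems become tractable once a tree-decomposition\footnote{The definitions are recalled in Section~\ref{sec:def-tw}.} of small width is at hand. Finding an optimal one is NP-hard~\cite{Arnborg87}, so one turns to approximation. On $n$-vertex graphs of treewidth~$k$, ratio~2 is achievable in time $2^{O(k)}n$~\cite{Korhonen21}. The best ratio known in polynomial time is $O(\sqrt{\log k})$, due to Feige, Hajiaghayi, and Lee~\cite{Feige08}. For pathwidth and treedepth it is $O(\log n)$~\cite{Anand26}.

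Lower bounds came much later. Wu, Austrin, Pitassi, and Liu~\cite{Wu14} excluded every constant ratio under the Small Set Expansion Hypothesis. The first multiplicative gap under $\mathrm P\neq\mathrm{NP}$ was Bonnet's factor $1.00005$~\cite{Bonnet24}, followed by a factor $1.0003$ for treedepth~\cite{BNS25}. In 2026, OpenAI~\cite{OpenAI26} released a proof that \textsc{Uniform Sparsest Cut} is NP-hard to approximate within any constant. Bonnet~\cite{Bonnet26} derived from it the same conclusion for treewidth and many related parameters, even on cubic bipartite graphs. These last two reductions fix the ratio in advance, and state no bound on how the exponent of their running time depends on it. To our knowledge, no explicit unbounded ratio has been ruled out for \textsc{Treewidth} under a standard assumption.

We rule out a power of the logarithm. Let QP be the class of problems solvable in deterministic quasi-polynomial time, that is, in time $2^{(\log N)^{O(1)}}$ on inputs of size~$N$. There is an absolute constant $c>0$ for which the following three theorems hold.

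\begin{theorem}\label{thm:main}
Unless $\mathrm{NP}\subseteq\mathrm{QP}$, no polynomial-time, or even quasi-polynomial-time, algorithm approximates \textsc{Treewidth} within $(\log n)^c$ on $n$-vertex graphs. The same holds for \textsc{Pathwidth} and for \textsc{Treedepth}.
\end{theorem}

\begin{theorem}\label{thm:time}
Unless \textsc{3-SAT} instances of size $N$ can be solved in time $2^{N^{o(1)}}$, none of these three problems can be approximated within $(\log n)^c$ in time $2^{2^{(\log n)^c}}$.
\end{theorem}

Both follow from a single gap reduction.

\begin{theorem}\label{thm:gap}
There is a deterministic quasi-polynomial-time algorithm that maps a graph $H$ to an $n$-vertex graph $G$ and a positive integer $\tau$ such that
\begin{itemize}
\item if $H$ is 3-colorable, then $\td(G)\leqslant\tau$, and
\item if $H$ is not 3-colorable, then $\tw(G)>\tau(\log n)^c$.
\end{itemize}
\end{theorem}

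Theorem~\ref{thm:main} shows that the ratio of~\cite{Feige08} is optimal up to the value of the exponent. For instance, it excludes the ratios $(\log\log n)^{O(1)}$ and $(\log\mathrm{OPT})^{o(1)}$. Its assumption is stronger than $\mathrm P\neq\mathrm{NP}$ and our graphs have unbounded degree, so it does not subsume~\cite{Bonnet26}. The assumption of Theorem~\ref{thm:time} is much weaker than the Satisfiability Hypothesis, which has been proposed as a replacement for the Exponential-Time Hypothesis~\cite{MIT26}.

\medskip
\textbf{Techniques.}
The reduction has three steps. In Section~\ref{sec:pcp} we encode a 3-coloring by tables indexed by matrices, which can be verified by reading a constant number of bits. Each table is affine along lines whose direction has rank one, and two random points of such a line are almost independent.

In Section~\ref{sec:sets} we build a weighted set system, in the spirit of \textsc{Min $k$-Union}~\cite{CDM17}. Its elements are conjunctions of $O(L)$ local statements about the tables. If $H$ is 3-colorable, the true conjunctions have density $p=2^{-\Theta(L)}$ and meet sets of constant total weight. Otherwise, any collection of about that density meets sets of total weight $2^{\Omega(L)}$. The main danger is a collection that selects conjunctions according to which positions they mention, ignoring what they say about them. The mixing of the lines excludes this.

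In Section~\ref{sec:main} we take multisets of about $1/p$ elements. The small collection becomes a balanced cut of a hypergraph: does the multiset contain a true conjunction? The graph $G$ is the intersection graph of the hyperedges of a Cartesian power of this hypergraph. The gap is $2^{\Omega(L)}$ while $\log n$ is $2^{O(L)}(\log |V(H)|)^4$, so $L\approx\log\log|V(H)|$ gives Theorem~\ref{thm:gap}.

The first two steps follow the plan laid out in \cite[Section~1.2]{OpenAI26}. We take from it the encoding by minors, the use of rank-one directions, the correction of line identities on most directions, the notion of a calibrated monotone valuation, and the idea of extracting one from a long conjunction by an entropy argument. The use of mixing queries for cut problems goes back to Khot~\cite{Khot06}. Passing to tuples in order to balance a small set is an idea of Raghavendra, Steurer, and Tulsiani~\cite{RST12}, and the final Cartesian power is from~\cite{Bonnet26}. We invoke no statement of these papers.

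What makes a polylogarithmic gap possible is that treewidth concerns \emph{vertex} cuts. One vertex of $G$ can stand for a hyperedge containing \emph{all} the conjunctions that imply a given statement. The valuations we obtain are then exactly monotone. This leads to a short extraction lemma that tolerates a loss exponential in~$L$ (Lemma~\ref{lem:extract}). An isoperimetric inequality for symmetric functions (Lemma~\ref{lem:sym}) then transfers the gap to cuts at the price of a square root.

\medskip
\textbf{Further work.}
Our constant $c$ is tiny, and we did not try to optimize it. The obvious question is whether any $c<1/2$ works. A second question is whether an explicit unbounded ratio can be excluded under $\mathrm P\neq\mathrm{NP}$; our multisets of unbounded size are the main obstacle. Finally, we rely on large hyperedges, so we obtain nothing for graphs of bounded degree, for \textsc{Cutwidth}, or for \textsc{Uniform Sparsest Cut}.

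\section{Definitions and Notation}

We write $[i]$ for $\{1,\ldots,i\}$, and $[\![\cdot]\!]$ for the indicator of a statement. The logarithm $\log$ is binary and $\ln$ is natural. An algorithm \emph{approximates} a parameter within $\alpha$ if it returns a number between the parameter and $\alpha$ times the parameter.

\subsection{Probability and Hypergraphs}

Unless stated otherwise, random elements of finite sets are uniform and independent. For real functions on a finite set, $\langle f,g\rangle:=\E[fg]$ and $\|f\|^2:=\E[f^2]$. The \emph{density} $\dens(S)$ of a subset $S$ is its uniform measure.

We use the following textbook facts; see~\cite{BLM13}. The Efron--Stein inequality states that a function $f$ of independent variables satisfies $\Var f\leqslant\sum_i\E\Var_i f$, where $\Var_i$ is the variance in the $i$-th variable. The relative entropy $\KL(\mu\|\nu):=\E_\mu\ln(\mu/\nu)$ is nonnegative, is convex in $\mu$, and obeys the chain rule. It is at least $\ln(1/\nu(S))$ if $\mu$ is supported on~$S$, with equality if $\mu$ is $\nu$ conditioned on~$S$. Pinsker's inequality states that $\E_\nu|\mu/\nu-1|\leqslant\sqrt{2\KL(\mu\|\nu)}$.

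A \emph{weighted hypergraph} on $X$ is an indexed family of nonempty subsets of~$X$, its \emph{hyperedges}, with positive weights. The same subset may appear with several indices. For $\chi\colon X\to\{0,1\}$, we denote by $\cut(\chi)$ the total weight of the hyperedges on which $\chi$ is not constant.

\subsection{Treewidth, Pathwidth, and Treedepth}\label{sec:def-tw}

A \emph{tree-decomposition} of a graph $G$ consists of a tree $T$ and a \emph{bag} $\beta(t)\subseteq V(G)$ for each node~$t$. The two ends of each edge must share a bag, and the nodes whose bags contain a given vertex must form a nonempty subtree. The \emph{treewidth} $\tw(G)$ is the least possible size of a largest bag, minus one. The \emph{pathwidth} $\pw(G)$ is obtained by requiring $T$ to be a path. In any tree-decomposition, every clique is contained in a bag; see for instance~\cite{Bonnet24}.

The \emph{treedepth} $\td(G)$ is $0$ if $G$ has no vertex, is $1+\min_v\td(G-v)$ if $G$ is connected, and is the maximum over the components otherwise. Thus $\td(G)\leqslant|S|+\td(G-S)$ for every $S\subseteq V(G)$. Every nonempty graph satisfies $\tw(G)\leqslant\pw(G)\leqslant\td(G)-1$~\cite{BGHK95}.

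\section{A Proof System on Matrices}\label{sec:pcp}

Let $\F$ be the field with $q:=2^9$ elements, which we also view as the vector space $\F_2^9$. We set $\lambda:=1/128$ and $\varepsilon_0:=2^{-50}$.

\subsection{Tame Functions}

Let $Z=\F^{a\times b}$ be a space of matrices. A \emph{line} is a map $t\mapsto M+tuv^\top$ from $\F$ to~$Z$, where $M\in Z$, $u\in\F^a$, and $v\in\F^b$. The pair $(u,v)$ is its \emph{direction}; we allow $u$ or $v$ to be zero. A function from $Z$ to $\F_2$ or to $\F$ is \emph{tame} if it is $\F_2$-affine in $t$ on every line. An $\F$-valued function is tame if and only if its nine coordinates are.

A \emph{square} is a tuple $W=(u,v,\alpha,\alpha')$ with $\alpha,\alpha'\in\F$. Its \emph{offsets} are $w_0=0$, $w_1=\alpha uv^\top$, $w_2=\alpha' uv^\top$, and $w_3=w_1+w_2$. We set
\[\Delta_Wf(M):=\sum_{i=0}^3f(M+w_i).\]
Then $f$ is tame if and only if $\Delta_Wf$ vanishes identically for every~$W$.

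For fixed $M_0$, any minor of $M+M_0$ has degree at most~1 in $t$ on every line. As $t\mapsto t^2$ is additive, \emph{every sum of such minors and of products of two such minors is tame}.

\begin{lemma}\label{lem:mix}
Let $\mathcal D$ contain at least half of the directions, and let $\T f(M):=\E f(M+tuv^\top)$, where $(u,v)\in\mathcal D$ and $t\in\F$ are random. Every $f\colon Z\to\mathbb R$ satisfies
\[\langle f,\T f\rangle\leqslant(\E f)^2+\lambda\|f\|^2\qquad\text{and}\qquad\|\T f\|\leqslant|\E f|+\lambda\|f\|.\]
\end{lemma}
\begin{proof}
The characters $M\mapsto(-1)^{\operatorname{Tr}\sum_{i,j}A_{ij}M_{ij}}$, for $A\in Z$, form an orthonormal eigenbasis of~$\T$. Averaging over $t$ shows that the eigenvalue of $A$ is $\Pr_{(u,v)\in\mathcal D}[u^\top Av=0]$. If $A\neq0$, at most a $2/q$ fraction of all directions satisfy $u^\top Av=0$. So this eigenvalue lies between $0$ and $4/q=\lambda$.
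\end{proof}

\begin{lemma}\label{lem:dist}
Let $f\colon Z\to\F$ be such that, on every line, each coordinate of $f$ is a polynomial of degree at most~3 in the nine coordinates of~$t$. Then the support of $f$ is empty or has density more than $1/10$.
\end{lemma}
\begin{proof}
Let $g$ be the indicator of the support and assume that $\rho:=\E g>0$. A nonzero Boolean polynomial of degree at most~3 is nonzero on at least one eighth of its inputs. Hence $\T g\geqslant1/8$ on the support, where $\mathcal D$ is the set of all directions. Lemma~\ref{lem:mix} gives $\rho/8\leqslant\rho^2+\lambda\rho$, so $\rho\geqslant1/8-\lambda>1/10$.
\end{proof}

We next show that tameness is locally testable. The first two parts of the proof are in the style of~\cite{DELLM22}, and the last is the grid argument of~\cite{RS96}.

\begin{lemma}\label{lem:correct}
If $f\colon Z\to\F_2$ satisfies $\Pr_{M,W}[\Delta_Wf(M)\neq0]\leqslant\varepsilon_0$, then $f$ differs from some tame function on a set of density at most $3\varepsilon_0$.
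\end{lemma}
\begin{proof}
Let $\mathcal D$ be the set of directions $(u,v)$ such that, for all $\alpha,\alpha'$, the support of $\Delta_{(u,v,\alpha,\alpha')}f$ has density at most $\sqrt{\varepsilon_0}$. By Markov's inequality and a union bound, $\mathcal D$ misses at most a fraction $q^2\sqrt{\varepsilon_0}=1/128$ of the directions. From now on, random squares have their direction in~$\mathcal D$, and $\T$ is the operator of~$\mathcal D$. For the current function $g\colon Z\to\F_2$, we set
\[e_W(M):=[\![\Delta_Wg(M)\neq0]\!],\qquad h(M):=\E_W\,e_W(M),\qquad\nu:=\E h.\]
Note that $e_W(M+w_i)=e_W(M)$ for every offset $w_i$ of~$W$. Initially $g=f$, and $\nu\leqslant2\varepsilon_0$.

\smallskip\emph{Flipping values.}
While some $M$ has $h(M)>3/5$, flip $g(M)$. If the offsets of $W$ are distinct, this toggles $e_W$ exactly at the four points $M+w_i$. Otherwise $e_W$ is identically zero. So each flip lowers $\nu$ by at least $4(2h(M)-1)/|Z|>\frac{4}{5|Z|}$, and there are at most $3\varepsilon_0|Z|$ flips. At the end, $h\leqslant3/5$ everywhere, $\nu\leqslant2\varepsilon_0$, and $\E e_W\leqslant\sqrt{\varepsilon_0}+12\varepsilon_0$ for every $W$ with direction in~$\mathcal D$.

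\smallskip\emph{No violation remains on $\mathcal D$.}
Take independent squares $W,W'$ with offsets $w_i,w'_j$. Summing $g(M+w_i+w'_j)$ in two ways gives
\begin{equation}\label{eq:grid}
\sum_{i=0}^3\Delta_{W'}g(M+w_i)=\sum_{j=0}^3\Delta_Wg(M+w'_j).
\end{equation}
If $e_W(M)\neq e_{W'}(M)$, one of the six terms with $i\neq0$ or $j\neq0$ is nonzero. Each of these terms is nonzero with probability $\T h(M)$. Hence $2h(1-h)\leqslant6\T h$, and so $h\leqslant8\T h$ pointwise. By Lemma~\ref{lem:mix}, $\|h\|\leqslant8\nu+8\lambda\|h\|$, which yields $\|h\|\leqslant9\nu$.

If $e_W(M)=1$, one of the seven other terms of~\eqref{eq:grid} is nonzero. Thus
\[e_W(M)\leqslant\sum_{i=0}^3e_W(M+w_i)\,e_{W'}(M+w_i)+\sum_{j=1}^3e_W(M)\,e_W(M+w'_j).\]
Averaging over $M,W,W'$ and using Lemma~\ref{lem:mix} again,
\[\nu\leqslant4\|h\|^2+3\,\E_W\langle e_W,\T e_W\rangle\leqslant\big(324\nu+3(\sqrt{\varepsilon_0}+12\varepsilon_0+\lambda)\big)\nu\leqslant\nu/2.\]
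Therefore $\nu=0$.

\smallskip\emph{The other directions.}
Call a direction \emph{good} if $g$ is $\F_2$-affine on all lines with this direction. We have shown that every direction of $\mathcal D$ is good. Fix $u$ such that $(u,v)$ is good for more than $6/7$ of the vectors~$v$. We claim that $(u,v)$ is good for every~$v$.

Fix $v,M,\alpha,\alpha'$, and let $(t_0,\ldots,t_3):=(0,\alpha,\alpha',\alpha+\alpha')$. Let $\{s_0=0,s_1,s_2,s_3\}$ be an additive subgroup of $\F$ of order~4. For random $v_1,v_2$, each of the seven vectors $v_1+t_iv_2$ ($0\leqslant i\leqslant3$) and $v+s_jv_2$ ($1\leqslant j\leqslant3$) is uniform. So for some choice of $v_1,v_2$, they all form good directions with~$u$. Consider the $4\times4$ array with entries
\[g\big(M+u(t_iv+s_jv_1+t_is_jv_2)^\top\big).\]
It sums to zero for each fixed $i$, and for each fixed $j\neq0$. Hence it also sums to zero for $j=0$, which proves the claim.

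The claim also holds with the roles of $u$ and $v$ exchanged. Fewer than $1/49$ of the directions are not good, so the claim applies to more than $6/7$ of the vectors~$u$. Its symmetric version then applies to every~$v$. Thus $g$ is tame.
\end{proof}

\subsection{Construction of the Checks}\label{sec:checks}

Let $H$ be a graph. After adding isolated vertices, we assume that $V(H)=\F_2^d$, where $d$ is larger than a suitable constant. Let $E\colon\F_2^{d}\times\F_2^d\to\F_2$ be its adjacency function.

For $x\in\F_2^{a}$, $M\in\F^{a\times a}$, and $\phi\colon\F_2^a\to\F_2$, we set
\[\delta_x(M):=\det\big(M+I+\diag(x)\big)\qquad\text{and}\qquad\widehat\phi:=\sum_x\phi(x)\,\delta_x.\]
The function $\widehat\phi$ is tame. For $y\in\F_2^a$ we have $\delta_x(\diag(y))=[\![x=y]\!]$, so $\widehat\phi(\diag(y))=\phi(y)$.

Let $Z^*$ be the space of matrices over $\F$ with rows indexed by $\{0\}\cup[2d]$ and columns indexed by $[2d]\cup[2d]^3$. Given $N\in Z^*$, we always denote by $M$ its submatrix with rows and columns in $[2d]$, and by $M',M''$ the two diagonal $d\times d$ blocks of~$M$. Let $\Gamma(M)\in Z^*$ be the matrix whose entry in row $0$ and column $(i,j,k)$ is
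\[(M_{ij}+[\![i=j]\!])\,M_{ik},\]
and whose other entries are zero. Observe that $\Gamma(\diag(x))=0$ for every $x\in\F_2^{2d}$. Also, $N\mapsto N+\Gamma(M)$ is a bijection of $Z^*$ that leaves $M$ unchanged.

A \emph{proof} consists of eleven $\F$-valued tables: $g_1,g_2$ on $\F^{d\times d}$, and for each $\ell\in[3]$, a table $b_\ell$ on $\F^{2d\times2d}$ and two tables $R_\ell,R'_\ell$ on~$Z^*$. We write $g_3:=1+g_1+g_2$. Splitting the values into coordinates, a proof is also a list of 99 \emph{Boolean tables}, with $2^{O(d^4)}$ entries in total. Let $\Omega$ be the $\F_2$-vector space of the proofs whose tables are all tame.

There are 105 \emph{checks}. For each Boolean table $f$, a \emph{square check} draws a point and a square~$W$, and accepts if $\Delta_Wf$ vanishes at that point. For each $\ell\in[3]$, two \emph{product checks} draw $N\in Z^*$ and accept if, respectively,
\begin{align}
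\widehat E(M)\,\big(b_\ell(M)+g_\ell(M')\big)&=R_\ell(N+\Gamma(M))+R_\ell(N),\label{eq:p1}\\
b_\ell(M)\,g_\ell(M'')&=R'_\ell(N+\Gamma(M))+R'_\ell(N).\label{eq:p2}
\end{align}
Each check reads a fixed number of bits, at most~45. Each bit is read at a uniformly distributed point of a fixed Boolean table.

\subsection{If $H$ Is 3-Colorable, Some Proof Is Always Accepted}

The tables $R_\ell,R'_\ell$ certify that a product vanishes on the Boolean diagonal matrices. Certificates of this kind are standard in algebraic proof systems~\cite{BS08}, and a similar way to pack one into a single table appears in~\cite{ABSSW25}. Here we also need the certificate to be tame.

\begin{lemma}\label{lem:cert}
If $\phi,\psi\colon\F_2^{2d}\to\F_2$ have disjoint supports, there is a tame $R\colon Z^*\to\F$ such that $\widehat\phi(M)\widehat\psi(M)=R(N+\Gamma(M))+R(N)$ for every $N\in Z^*$.
\end{lemma}
\begin{proof}
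By linearity it is enough to treat a product $\delta_x\delta_y$ with $x\neq y$. Up to exchanging $x$ and~$y$, there is an $i$ with $x_i=0$ and $y_i=1$. Expanding both determinants along row $i$ gives
\[\delta_x(M)\,\delta_y(M)=\sum_{j,k\in[2d]}(M_{ij}+[\![i=j]\!])\,M_{ik}\;C_j(M)\,C'_k(M),\]
where $C_j$ is the $(i,j)$ cofactor of $M+I+\diag(x)$, and $C'_k$ is the $(i,k)$ cofactor of $M+I+\diag(y)$.

Add $I+\diag(x)$ to the block $M$ of~$N$. Let $C^+_{jk}(N)$ be the minor of the resulting matrix with rows $\{0\}\cup([2d]\setminus\{i\})$ and columns $\{(i,j,k)\}\cup([2d]\setminus\{j\})$. Adding $\Gamma(M)$ to $N$ alters a single entry of this minor, the one in row $0$ and column $(i,j,k)$, and the cofactor of that entry is $C_j(M)$. Hence
\[C^+_{jk}(N+\Gamma(M))+C^+_{jk}(N)=(M_{ij}+[\![i=j]\!])\,M_{ik}\,C_j(M).\]
So $R(N):=\sum_{j,k}C^+_{jk}(N)\,C'_k(M)$ satisfies the identity. It is a sum of products of two minors, and is therefore tame.
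\end{proof}

\begin{lemma}\label{lem:complete}
If $H$ is 3-colorable, some proof in $\Omega$ is accepted by every check with probability~1.
\end{lemma}
\begin{proof}
Summing $\delta_x$ over both values of one coordinate $x_i$ amounts to deleting row and column $i$ from the determinant. It follows that $\sum_x\delta_x=1$. It also follows that, for $\phi\colon\F_2^d\to\F_2$, the functions $(x',x'')\mapsto\phi(x')$ and $(x',x'')\mapsto\phi(x'')$ are encoded by $\widehat\phi(M')$ and $\widehat\phi(M'')$.

Let $\phi_1,\phi_2,\phi_3$ be the indicators of the color classes, and $\psi_\ell(x',x''):=E(x',x'')\phi_\ell(x')$. Set $g_\ell:=\widehat{\phi_\ell}$, which agrees with $g_3=1+g_1+g_2$, and $b_\ell:=\widehat{\psi_\ell}$. The functions $E$ and $\psi_\ell+\phi_\ell(x')$ have disjoint supports. So do $\psi_\ell$ and $\phi_\ell(x'')$, because the coloring is proper. Lemma~\ref{lem:cert} provides $R_\ell$ and~$R'_\ell$.
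\end{proof}

\subsection{If Some Proof Is Almost Always Accepted, $H$ Is 3-Colorable}

\begin{lemma}\label{lem:sound}
If some proof, not necessarily in $\Omega$, is rejected by each check with probability at most $\varepsilon_0$, then $H$ is 3-colorable.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:correct} to each Boolean table. We get a proof in $\Omega$ that each product check rejects with probability at most $\varepsilon_0+45\cdot3\varepsilon_0<1/10$. We claim that this proof satisfies \eqref{eq:p1} and~\eqref{eq:p2} for every~$N$.

Consider a line $N+tD$ of $Z^*$, where $D=uv^\top$. Along it, $M$, $M'$, and $M''$ also move along lines. Each left-hand side is thus a product of two $\F_2$-affine functions of~$t$, and has degree at most~2 in the coordinates of~$t$. The matrix $\Gamma(M)$ takes the form $\Gamma_0+t\Gamma_1+t^2\Gamma_2$, where each $\Gamma_i$ is supported on row~$0$ and so has rank at most~1. If $R$ is tame, the map
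\[(t_0,t_1,t_2)\mapsto R(N+\Gamma_0+t_0D+t_1\Gamma_1+t_2\Gamma_2)\]
is $\F_2$-affine in each of its three arguments, hence has degree at most~3 over~$\F_2$. This remains true after the $\F_2$-linear substitution $(t_0,t_1,t_2)=(t,t,t^2)$. So Lemma~\ref{lem:dist} applies to the difference of the two sides of each equation, and the claim follows.

Give each vertex $x$ a color $\ell$ with $g_\ell(\diag(x))\neq0$. One exists since $g_1+g_2+g_3=1$. Suppose that an edge $x'x''$ has both ends colored~$\ell$, and take $N$ with $M=\diag(x',x'')$. Then $\Gamma(M)=0$, so both right-hand sides vanish. By~\eqref{eq:p1}, $b_\ell(M)=g_\ell(M')\neq0$. By~\eqref{eq:p2}, $g_\ell(M'')=0$, a contradiction.
\end{proof}

\section{A Set System with a Gap}\label{sec:sets}

Let $\mathcal B$ be an indexed family of weighted subsets of a set $\mathcal A$. For $S\subseteq\mathcal A$, we denote by $\cost(S)$ the total weight of the members of $\mathcal B$ that meet~$S$. This section proves the following.

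\begin{proposition}\label{prop:sets}
There are constants $\gamma\in(0,1)$ and $K$ with the following property. Given $H$ on $2^d$ vertices and an integer $L\geqslant1$, one can compute in time $2^{O(Ld^4)}$ a rational $p\in(0,1/2]$ with $1/p=2^{O(L)}$, a set $\mathcal A$ with $|\mathcal A|\geqslant2$, and a family $\mathcal B$ of subsets of $\mathcal A$ with positive rational weights of sum at most $K/p$, such that
\begin{enumerate}
\item[(i)] if $H$ is 3-colorable, some $S\subseteq\mathcal A$ has $\dens(S)=p$ and $\cost(S)\leqslant K$;
\item[(ii)] otherwise, every $S\subseteq\mathcal A$ has $\cost(S)\geqslant\sqrt{e^{\gamma L}\dens(S)/p}$.
\end{enumerate}
\end{proposition}

\subsection{Construction of $(\mathcal A,\mathcal B)$}

A \emph{predicate} is a subset of~$\Omega$. A \emph{law} is a finite set of equally likely outcomes, each describing a predicate; we use the same letter for an outcome and for its predicate. We define $J:=3\cdot99+105$ laws $\mathcal L_1,\ldots,\mathcal L_J$, each with a constant \emph{target} $p_j\in(0,1)$.

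Fix a Boolean table $f$. For a point $z$ of its domain and $s\in\F_2$, the \emph{literal} $\Lambda_z^s$ is the set of proofs in $\Omega$ with $f(z)=s$. Draw $M,u,v$, then $t,t'\in\F$ and $s,s'\in\F_2$, and set $z:=M+tuv^\top$ and $z':=M+t'uv^\top$. The three laws of $f$ output
\[\Lambda_z^s,\qquad\Lambda_z^s\cap\Lambda_{z'}^{s'},\qquad\Lambda_z^s\cup\Lambda_{z'}^{s'},\]
and have targets $1/2$, $1/4$, and $3/4$, respectively.

Fix a check, and say that it reads $a$ bits. Draw its random choices $\xi$, and $\sigma\in\F_2^a$. If the check accepts the answers $\sigma$, let $P_{\xi,\sigma}$ be the set of proofs in $\Omega$ on which it reads~$\sigma$. Otherwise let $P_{\xi,\sigma}:=\emptyset$. The law of the check outputs $P_{\xi,\sigma}$ and has target~$2^{-a}$.

The targets are chosen so that a proof $\pi$ given by Lemma~\ref{lem:complete} satisfies
\begin{equation}\label{eq:honest}
\Pr_{P\sim\mathcal L_j}[\pi\in P]=p_j\qquad\text{for every }j\in[J].
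\end{equation}

An \emph{atom} is a tuple made of $2L$ outcomes of each law, and its predicate is the intersection of their predicates. Let $\mathcal A$ be the set of atoms, $p:=\prod_jp_j^{2L}$, and $K:=J+2$. The family $\mathcal B$ has the following members:
\begin{itemize}
\item the set $\mathcal A$ itself, with weight 1;
\item every singleton, with weight $1/(p|\mathcal A|)$;
\item for every $j\in[J]$ and every tuple of $L$ outcomes of $\mathcal L_j$, with intersection $Q$, the set of all atoms whose predicate is contained in~$Q$, with weight $(p_j|\mathcal L_j|)^{-L}$.
\end{itemize}
The total weight is $1+1/p+\sum_jp_j^{-L}\leqslant K/p$.

Each law has $2^{O(d^4)}$ outcomes. Whether the predicate of an atom is contained in $Q$ depends only on the projection of $\Omega$ to $O(L)$ entries, which Gaussian elimination computes. The construction thus takes time $2^{O(Ld^4)}$.

\subsection{From Valuations to Colorings}

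A \emph{valuation} is a map $V$ from predicates to $\{0,1\}$ such that $V(P)\leqslant V(Q)$ whenever $P\subseteq Q$. We call $P$ \emph{true} if $V(P)=1$, and \emph{false} otherwise. The valuation is \emph{$\varepsilon$-calibrated} if $|\E_{P\sim\mathcal L_j}V(P)-p_j|\leqslant\varepsilon$ for every $j\in[J]$.

A valuation need not come from a proof. It may, for instance, declare both literals true at half of the points and both false at the others. The next lemma shows that calibration prevents this.

\begin{lemma}\label{lem:odd}
Let $V$ be an $\varepsilon$-calibrated valuation with $\varepsilon\leqslant1$. In each Boolean table, the points $z$ where not exactly one of $\Lambda_z^0,\Lambda_z^1$ is true have density at most $224\varepsilon$.
\end{lemma}
\begin{proof}
Fix a table $f$ and set $o(z):=V(\Lambda_z^0)+V(\Lambda_z^1)-1\in\{-1,0,1\}$. We have to bound $\rho:=\|o\|^2$. Calibration of the literals gives $|\E o|\leqslant2\varepsilon$. Draw $M,u,v,t,t'$, and hence $z,z'$, as in the laws of~$f$. Abbreviate $o:=o(z)$ and $o':=o(z')$, and let $\bar o:=\E[o\mid M,u,v]$ be the average along the line. By Lemma~\ref{lem:mix},
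\[\kappa:=\E[oo']=\E[\bar o^2]\leqslant\lambda\rho+4\varepsilon^2.\]

\emph{Intersections and unions.}
For all $s,s'$, monotonicity gives
\[V(\Lambda_z^s\cap\Lambda_{z'}^{s'})\leqslant\min\{V(\Lambda_z^s),V(\Lambda_{z'}^{s'})\}\quad\text{and}\quad V(\Lambda_z^s\cup\Lambda_{z'}^{s'})\geqslant\max\{V(\Lambda_z^s),V(\Lambda_{z'}^{s'})\}.\]
Call $(z,z')$ \emph{faithful} if these eight inequalities are equalities, and let $\theta$ be the probability that it is not. The four minima sum to $(1+o)(1+o')$, and the four maxima sum to $4-(1-o)(1-o')$. In expectation, the values of the four intersections sum to at least $1-4\varepsilon$, and those of the four unions to at most $3+4\varepsilon$. Adding up the eight slacks, we get
\[\theta\leqslant\E\big[(1+o)(1+o')+(1-o)(1-o')\big]-2+8\varepsilon=2\kappa+8\varepsilon.\]

\emph{Sums.}
Let $\Sigma^s$ be the set of proofs in $\Omega$ with $f(z)+f(z')=s$, and let $\omega:=V(\Sigma^0)+V(\Sigma^1)-1$. We have
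\[\Lambda_z^s\cap\Lambda_{z'}^{s'}\subseteq\Sigma^{s+s'}\qquad\text{and}\qquad\Sigma^{s+s'+1}\subseteq\Lambda_z^s\cup\Lambda_{z'}^{s'}.\]
So on a faithful pair, $\Sigma^{s+s'}$ is true if $\Lambda_z^s$ and $\Lambda_{z'}^{s'}$ are both true, and $\Sigma^{s+s'+1}$ is false if they are both false. It follows that $\omega=1$ if $o+o'>0$, that $\omega=-1$ if $o+o'<0$, and that $\omega=0$ if $o=o'=0$. In particular, faithful pairs satisfy $|o+o'|=\omega(o+o')$ and $\omega^2\leqslant o^2+o'^2$. Therefore
\[\E|o+o'|\leqslant\E[\omega(o+o')]+4\theta\qquad\text{and}\qquad\E[\omega^2]\leqslant2\rho+\theta.\]

\emph{Using tameness.}
Every proof in $\Omega$ satisfies $f(z)+f(z')=f(M)+f(M+(t+t')uv^\top)$. Hence the sets $\Sigma^0,\Sigma^1$, and with them $\omega$, depend only on $(M,u,v,t+t')$. Given these values, each of $t$ and $t'$ is uniform. Thus $\E[\omega o]=\E[\omega o']=\E[\omega\bar o]$. Using $2\omega\bar o\leqslant\omega^2/8+8\bar o^2$, we obtain
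\[\rho\leqslant\rho+\kappa=\tfrac12\E[(o+o')^2]\leqslant\E|o+o'|\leqslant\frac{2\rho+\theta}8+8\kappa+4\theta\leqslant\frac\rho4+18\kappa+40\varepsilon.\]
As $18\kappa\leqslant\rho/4+72\varepsilon$, this gives $\rho\leqslant224\varepsilon$.
\end{proof}

\begin{lemma}\label{lem:decode}
If there is a $2^{-110}$-calibrated valuation, then $H$ is 3-colorable.
\end{lemma}
\begin{proof}
Let $V$ be such a valuation and $\varepsilon:=2^{-110}$. Some literal is false, so $V(\emptyset)=0$. Call an entry of a Boolean table \emph{decided} if exactly one of its two literals is true. Let $\pi^*$ be the proof that gives each decided entry the value of its true literal, and is zero elsewhere.

Fix a check reading $a\leqslant45$ bits, and set $n(\xi):=\sum_\sigma V(P_{\xi,\sigma})\leqslant2^a$. By calibration, $\E\,n(\xi)\geqslant1-2^a\varepsilon$. Suppose that all the entries read under $\xi$ are decided and that $P_{\xi,\sigma}$ is true. Then $P_{\xi,\sigma}\neq\emptyset$, so $\sigma$ is accepted. Moreover, the $a$ literals specified by $\sigma$ contain $P_{\xi,\sigma}$ and are thus true, so $\sigma$ is what the check reads on~$\pi^*$. For such $\xi$, we therefore have $n(\xi)\leqslant[\![\pi^*\text{ is accepted}]\!]$. By Lemma~\ref{lem:odd}, the other $\xi$ have probability at most $224a\varepsilon$. Hence $\pi^*$ is rejected with probability at most $2^a(1+224a)\varepsilon\leqslant\varepsilon_0$, and Lemma~\ref{lem:sound} applies.
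\end{proof}

\subsection{From Upward-Closed Families to Valuations}

Let $\mathcal F$ be a family of predicates that is closed under taking supersets. For $\bb\in\mathbb N^J$, let $Q_\bb$ be the intersection of independent samples, $b_j$ of them from $\mathcal L_j$ for each~$j$. We set $\Phi(\bb):=\Pr[Q_\bb\in\mathcal F]$, which is non-increasing in each coordinate. We denote by $\be_j$ the $j$-th unit vector and by $\one$ the all-ones vector.

If $\mathcal F$ consists of the predicates containing a proof that satisfies~\eqref{eq:honest}, then $\Phi(\bb)=\prod_jp_j^{b_j}$. The next lemma is a converse that allows an exponential error.

\begin{lemma}\label{lem:extract}
For every $\varepsilon>0$ there is a $\gamma\in(0,1)$, depending only on $\varepsilon$ and $J$, such that the following holds for all $L\geqslant1$. If
\[\Phi(2L\one)\geqslant e^{-\gamma L}\prod_jp_j^{2L}\qquad\text{and}\qquad\Phi(L\be_j)\leqslant e^{\gamma L}p_j^L\quad\text{for every }j\in[J],\]
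then there is an $\varepsilon$-calibrated valuation.
\end{lemma}
\begin{proof}
For every predicate $Q$, the map $P\mapsto[\![Q\cap P\in\mathcal F]\!]$ is a valuation. Its mean under $\mathcal L_j$ is
\[m_j(Q):=\Pr_{P\sim\mathcal L_j}[Q\cap P\in\mathcal F],\]
which is zero if $Q\notin\mathcal F$. We look for a $Q$ with $|m_j(Q)-p_j|\leqslant\varepsilon$ for all~$j$.

Let $\bb$ and $\bb+\be_j$ lie in the box $\{L,\ldots,2L\}^J$, on which $\Phi$ is positive. Let $\nu_\bb$ be the distribution of the samples defining $Q_\bb$, conditioned on $Q_\bb\in\mathcal F$. We set
\[\bar m_j(\bb):=\E_{\nu_\bb}\,m_j(Q_\bb)=\frac{\Phi(\bb+\be_j)}{\Phi(\bb)}\qquad\text{and}\qquad\dft_j(\bb):=\ln\frac{p_j}{\bar m_j(\bb)}+\gamma,\]
and call the latter the \emph{defect} of the step from $\bb$ to $\bb+\be_j$. Let $\nu^*$ be obtained from $\nu_{\bb+\be_j}$ by forgetting the last sample of~$\mathcal L_j$. Its density with respect to $\nu_\bb$ is $m_j(Q_\bb)/\bar m_j(\bb)$. We claim that
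\begin{equation}\label{eq:defect}
0\leqslant\KL(\nu^*\|\nu_\bb)\leqslant\dft_j(\bb).
\end{equation}

\emph{Proof of~\eqref{eq:defect}.}
Under $\nu_{\bb+\be_j}$, let $P_1,\ldots,P_L$ be $L$ of the samples of~$\mathcal L_j$. Their intersection always lies in~$\mathcal F$. So the relative entropy of their joint distribution with respect to $\mathcal L_j^L$ is at least $\ln(1/\Phi(L\be_j))\geqslant L(\ln(1/p_j)-\gamma)$. By the chain rule, this relative entropy is the sum over $i\in[L]$ of the expected relative entropy of $P_i$ given $P_1,\ldots,P_{i-1}$.

By convexity, each term can only grow if we condition on \emph{all} the samples other than~$P_i$. If $Q$ is the intersection of those samples, $P_i$ then follows $\mathcal L_j$ conditioned on an event of probability $m_j(Q)$. As the samples of $\mathcal L_j$ are exchangeable, each term is at most $\E_{\nu^*}\ln(1/m_j(Q_\bb))$. Hence $\E_{\nu^*}\ln m_j(Q_\bb)\leqslant\ln p_j+\gamma$. Subtracting $\ln\bar m_j(\bb)$ from both sides gives~\eqref{eq:defect}.

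\smallskip\emph{Finding a point where all defects are small.}
Since $\mathcal F$ is closed under supersets, we have $\Phi(L\one)\leqslant\prod_j\Phi(L\be_j)$. Along any increasing lattice path from $L\one$ to $2L\one$, the defects thus sum to
\[\ln\Big(\frac{\Phi(L\one)}{\Phi(2L\one)}\prod_jp_j^L\Big)+JL\gamma\leqslant\eta L,\qquad\text{where }\eta:=(2J+1)\gamma.\]
Start at $L\one$, and keep taking steps of defect more than $\eta$ as long as there is one. We cannot take $L$ such steps. Indeed, they would stay in the box and extend to a full path, whose other steps have nonnegative defect by~\eqref{eq:defect}. So we stop after fewer than $L$ steps, at a point $\bb$ with $0\leqslant\dft_j(\bb)\leqslant\eta$ for every~$j$.

At this point, $|\bar m_j(\bb)-p_j|\leqslant|\ln(p_j/\bar m_j(\bb))|\leqslant\eta$. By~\eqref{eq:defect} and Pinsker's inequality, we also have $\E_{\nu_\bb}|m_j(Q_\bb)-\bar m_j(\bb)|\leqslant\sqrt{2\eta}$. Hence some $Q$ satisfies
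\[\sum_j|m_j(Q)-p_j|\leqslant J\big(\eta+\sqrt{2\eta}\big),\]
which is at most $\varepsilon$ when $\gamma$ is small enough.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sets}}

Let $\gamma$ be given by Lemma~\ref{lem:extract} for $\varepsilon=2^{-110}$, and set $C:=e^{\gamma L}$.

Suppose that $H$ is 3-colorable. Let $\pi$ satisfy~\eqref{eq:honest}, and let $S$ be the set of atoms whose predicate contains~$\pi$. Then $\dens(S)=p$. The set $\mathcal A$ contributes 1 to $\cost(S)$, and so do the singletons together. A member of $\mathcal B$ defined by $Q$ meets $S$ only if $\pi\in Q$. For each $j$, this happens for a $p_j^L$ fraction of the tuples, which contribute at most~1 in total. Thus $\cost(S)\leqslant K$.

Suppose now that $H$ is not 3-colorable. Let $S\neq\emptyset$ and $\zeta:=\dens(S)/p$. We show that $\cost(S)\geqslant\sqrt{C\zeta}$.
\begin{itemize}
\item If $\zeta\leqslant1/C$, the set $\mathcal A$ gives $\cost(S)\geqslant1\geqslant\sqrt{C\zeta}$.
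\item If $\zeta\geqslant C$, the singletons give $\cost(S)\geqslant\zeta\geqslant\sqrt{C\zeta}$.
\item Otherwise, let $\mathcal F$ consist of the predicates that contain the predicate of some atom of~$S$. Then $\Phi(2L\one)\geqslant\dens(S)\geqslant p/C$. By Lemmas~\ref{lem:decode} and~\ref{lem:extract}, some $j$ has $\Phi(L\be_j)>Cp_j^L$. The members of $\mathcal B$ built from $\mathcal L_j$ contribute exactly $\Phi(L\be_j)/p_j^L$ to the cost. So $\cost(S)>C\geqslant\sqrt{C\zeta}$.\qed
\end{itemize}

\section{Treewidth Hardness}\label{sec:main}

We keep $p,\mathcal A,\mathcal B,K$ from Proposition~\ref{prop:sets}, and $C:=e^{\gamma L}$. We write $w(B)$ for the weight of $B\in\mathcal B$.

\subsection{Construction of $G(H)$}

Set $k:=\lceil1/p\rceil$, so that $1\leqslant pk\leqslant2$. Let $X$ be the set of multisets of $k$ atoms, and let $\mu$ be the distribution of the multiset formed by $k$ random atoms. For $y\in\mathcal A^{k-1}$ and $A\in\mathcal A$, we denote by $y+A\in X$ the multiset formed by $A$ and the entries of~$y$. For fixed $y$, the map $A\mapsto y+A$ is injective. Hence every point of $X$ has measure at most $1/|\mathcal A|\leqslant1/2$.

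The weighted hypergraph $\mathcal H_1$ on $X$ has, for every $y\in\mathcal A^{k-1}$, $B\in\mathcal B$, and $A'\in\mathcal A$, the hyperedge
\[\big\{y+A\;:\;A\in B\cup\{A'\}\big\}\qquad\text{of weight}\qquad w(B)/|\mathcal A|^k.\]
Its total weight is that of $\mathcal B$, hence at most $K/p$.

Let $r$ be the least positive integer with $r(15/16)^{r-1}K/p\leqslant1$. Then $r=O(L)$. We equip $X^r$ with the product measure $\mu^r$, and define a weighted hypergraph $\mathcal H$ on it. For every $i\in[r]$, every choice of $x_j\in X$ for $j\neq i$, and every hyperedge $e$ of $\mathcal H_1$, it has the hyperedge
\[\{x_1\}\times\cdots\times\{x_{i-1}\}\times e\times\{x_{i+1}\}\times\cdots\times\{x_r\}.\]
We say that this hyperedge is \emph{along coordinate $i$}. Its weight is the weight of $e$ times $\prod_{j\neq i}\mu(x_j)$.

Let $m$ be the number of hyperedges of~$\mathcal H$. For each hyperedge, of weight $w$ say, the graph $G:=G(H)$ has $\lceil mw\rceil$ vertices, called its \emph{copies}. Two distinct vertices of $G$ are adjacent if their hyperedges intersect. Note that any family of hyperedges of total weight $w$ has at most $m(w+1)$ copies in total.

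\subsection{If $H$ Is 3-Colorable, $\td(G)\leqslant(32K+2)m$}\label{sec:yes}

Let $S$ be given by Proposition~\ref{prop:sets}(i). Let $\chi(x):=1$ if the multiset $x$ contains an atom of~$S$, and $\chi(x):=0$ otherwise. We have $\mu(\chi=0)=(1-p)^k$, which lies between $4^{-pk}\geqslant1/16$ and $e^{-pk}\leqslant1/e$. So both classes of $\chi$ have measure at most $15/16$.

If $\chi$ is not constant on the hyperedge indexed by $(y,B,A')$, then $B$ meets $S$ or $A'\in S$. Therefore, in $\mathcal H_1$,
\[\cut(\chi)\leqslant\cost(S)+p\cdot K/p\leqslant2K.\]

For a binary string $z$ of length $i\leqslant r$, let $X_z$ be the set of $x\in X^r$ with $\chi(x_j)=z_j$ for all $j\leqslant i$. Let $G_z$ be the subgraph of $G$ induced by the copies of the hyperedges contained in~$X_z$. The empty string gives $G$ itself.

For $i<r$, let $\mathcal E_z$ be the family of hyperedges contained in $X_z$ but in neither $X_{z0}$ nor $X_{z1}$. They are along coordinate $i+1$, and come from hyperedges of $\mathcal H_1$ on which $\chi$ is not constant. Their first $i$ coordinates lie in prescribed classes of $\chi$, so their total weight is at most $2K(15/16)^i$. Since $X_{z0}$ and $X_{z1}$ are disjoint, deleting the copies of $\mathcal E_z$ from $G_z$ leaves the disjoint union of $G_{z0}$ and~$G_{z1}$.

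For $i=r$, let $\mathcal E_z$ be the family of all hyperedges contained in~$X_z$. Their total weight is at most $r(15/16)^{r-1}K/p\leqslant1$.

By induction, $\td(G)$ is at most the maximum, over the strings $z$ of length~$r$, of the number of copies of the hyperedges in $\bigcup_{z'}\mathcal E_{z'}$, where $z'$ ranges over the prefixes of~$z$. This union has weight at most $2K\sum_{i\geqslant0}(15/16)^i+1=32K+1$. We conclude that $\td(G)\leqslant(32K+2)m$.

\subsection{If $H$ Is Not 3-Colorable, $\tw(G)\geqslant m\sqrt C/24-1$}\label{sec:no}

The next lemma is a version, for symmetric functions, of Talagrand's square-root isoperimetric inequality~\cite{Talagrand93}. Symmetry is essential, since the inequality fails for a function of the first atom alone.

\begin{lemma}\label{lem:sym}
Every $\chi\colon X\to\{0,1\}$ satisfies
\[\Var_\mu\chi\leqslant\sqrt k\;\E_{y\in\mathcal A^{k-1}}\sqrt{\Var_{A\in\mathcal A}\chi(y+A)}.\]
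\end{lemma}
\begin{proof}
View $\chi$ as a symmetric function of independent atoms $A_1,\ldots,A_k$. Let
\[D_i:=\E[\chi\mid A_1,\ldots,A_i]-\E[\chi\mid A_1,\ldots,A_{i-1}],\]
so that $\Var\chi=\sum_i\E[D_i\chi]$.

Fix $A_1,\ldots,A_{i-1}$, and let $\tilde\chi$ be $\chi$ minus its conditional mean. The functions $\E[\tilde\chi\mid A_j]$, for $i\leqslant j\leqslant k$, are projections of $\tilde\chi$ onto pairwise orthogonal subspaces. By symmetry they all have the same norm, and the first one is~$D_i$. Since $\|\tilde\chi\|^2\leqslant1/4$, we get
\[\E_{A_i}[D_i^2]\leqslant\frac1{4(k-i+1)}.\]

Now fix all the atoms except~$A_i$. As $\E_{A_i}[D_i]=0$, the Cauchy--Schwarz inequality gives
\[\E_{A_i}[D_i\chi]\leqslant\frac{\sqrt{\Var_{A_i}\chi}}{2\sqrt{k-i+1}}.\]
By symmetry, $\E\sqrt{\Var_{A_i}\chi}$ does not depend on~$i$. The lemma follows from $\sum_{j=1}^kj^{-1/2}\leqslant2\sqrt k$.
\end{proof}

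\begin{lemma}\label{lem:cut}
If $H$ is not 3-colorable, every $\chi\colon X^r\to\{0,1\}$ satisfies $\cut(\chi)\geqslant\frac{\sqrt C}3\Var_{\mu^r}\chi$ in~$\mathcal H$.
\end{lemma}
\begin{proof}
First consider $\chi\colon X\to\{0,1\}$ and the hypergraph~$\mathcal H_1$. For $y\in\mathcal A^{k-1}$, let $S_y$ be a smallest of the two classes of the map $A\mapsto\chi(y+A)$. Then $\Var_A\chi(y+A)\leqslant\dens(S_y)\leqslant1/2$. If $B$ meets $S_y$ and $A'\notin S_y$, then $\chi$ is not constant on the hyperedge indexed by $(y,B,A')$. By Proposition~\ref{prop:sets}(ii) and Lemma~\ref{lem:sym},
\[\cut(\chi)\geqslant\frac12\,\E_y\cost(S_y)\geqslant\frac12\sqrt{\frac Cp}\;\E_y\sqrt{\dens(S_y)}\geqslant\frac12\sqrt{\frac C{pk}}\;\Var_\mu\chi\geqslant\frac{\sqrt C}3\Var_\mu\chi.\]

Now let $\chi\colon X^r\to\{0,1\}$. We apply the previous bound to the restrictions of $\chi$ where all the coordinates but the $i$-th are fixed. It shows that the hyperedges along coordinate $i$ contribute at least $\frac{\sqrt C}3\E\Var_i\chi$ to $\cut(\chi)$. We conclude by summing over $i$ and using the Efron--Stein inequality.
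\end{proof}

Let $(T,\beta)$ be any tree-decomposition of~$G$. For $x\in X^r$, the copies of the hyperedges containing $x$ form a clique. We choose a node $t(x)$ whose bag contains this clique. Let $t^*$ be a weighted centroid of $T$: for each component of $T-t^*$, the points $x$ with $t(x)$ in that component have total measure at most~$1/2$. Partition $X^r$ into one part for each component, and one singleton for each $x$ with $t(x)=t^*$. Every part has measure at most~$1/2$.

Suppose that a hyperedge contains points $x,x'$ from different parts. Its copies belong to $\beta(t(x))$ and to $\beta(t(x'))$, and the path from $t(x)$ to $t(x')$ contains~$t^*$. So all its copies belong to $\beta(t^*)$.

Give each part an independent random color in $\{0,1\}$. Two independent points drawn from $\mu^r$ lie in different parts with probability at least $1/2$, and thus get different colors with probability at least $1/4$. For a fixed coloring $\chi$, the probability that they get different colors is $2\Var\chi$. Hence some $\chi$, constant on every part, has $\Var\chi\geqslant1/8$. By Lemma~\ref{lem:cut},
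\[|\beta(t^*)|\geqslant m\cdot\cut(\chi)\geqslant m\sqrt C/24,\]
which is the claimed bound on $\tw(G)$.

\subsection{Instantiating the Reduction}

\textbf{Proof of Theorem~\ref{thm:gap}.}
We set $L:=\lceil\ln d\rceil$ and $\tau:=(32K+2)m$. Then $C\geqslant d^\gamma$, while $1/p$, $k$, and $r$ are all $d^{O(1)}$. Both $|\mathcal A|$ and $|\mathcal B|$ are $2^{O(Ld^4)}$. We have
\[m\leqslant r\,|\mathcal A|^{kr}\,|\mathcal B|\qquad\text{and}\qquad n:=|V(G)|\leqslant m\,(rK/p+1).\]
So there is an absolute constant $a\geqslant1$ with $\log n\leqslant d^a$. The graph $G$ is computed in time $2^{d^{O(1)}}$, which is quasi-polynomial in the size of~$H$.

Fix a rational $c$ with $0<c\leqslant\gamma/(3a)$, so that $(\log n)^c\leqslant d^{\gamma/3}$. If $H$ is 3-colorable, Section~\ref{sec:yes} gives $\td(G)\leqslant\tau$. Otherwise, Section~\ref{sec:no} gives
\[\tw(G)\geqslant m\,d^{\gamma/2}/24-1>(32K+2)\,m\,d^{\gamma/3}\geqslant\tau(\log n)^c,\]
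as $d$ is larger than a suitable constant.\qed

\medskip
\textbf{Proof of Theorem~\ref{thm:main}.}
Each of $\tw(G)$, $\pw(G)$, and $\td(G)$ is at most $\tau$ if $H$ is 3-colorable, and exceeds $\tau(\log n)^c$ otherwise. Approximating any of them within $(\log n)^c$ thus tells the two cases apart. Quasi-polynomial functions are closed under composition, and \textsc{3-Coloring} is NP-complete~\cite{GJS76}. So a quasi-polynomial-time approximation algorithm would imply $\mathrm{NP}\subseteq\mathrm{QP}$.\qed

\medskip
\textbf{Proof of Theorem~\ref{thm:time}.}
On our instances, $(\log n)^c\leqslant d^{1/3}$. An approximation algorithm running in time $2^{2^{(\log n)^c}}$ would therefore decide whether $H$ is 3-colorable in time $2^{d^{O(1)}}+2^{2^{d^{1/3}}}=2^{|V(H)|^{o(1)}}$. Composing with a polynomial-time reduction from \textsc{3-SAT} to \textsc{3-Coloring} gives running time $2^{N^{o(1)}}$ on formulas of size~$N$.\qed

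\end{document}
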